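\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\p}{\partial}

\begin{document}
\title{Nonlinear instability of periodic gravity waves with vorticity}
\author{Claude}
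\date{Autonomous unpublished manuscript}

\begin{abstract}
We study periodic traveling gravity waves of finite depth with general vorticity. Waves of small amplitude over any linearly unstable shear flow are shown to be linearly and nonlinearly unstable, with no condition on the inflection points of the flow or on the wavelength. More generally, a wave of any amplitude without stagnation is nonlinearly unstable as soon as it has a growing mode. Each growing mode is the leading term of an exact solution that tends to the wave as $t\to-\infty$. Interior stagnation is allowed if the growth rate exceeds three times the Lyapunov exponent of the steady flow. The solutions are convergent series of exponentials, and their construction loses no derivatives.
\end{abstract}
\maketitle

\section{Introduction}

Consider a planar layer of ideal fluid under gravity, with period $L$ in the horizontal variable $x$. At time $t$ it fills a region $\Omega(t)\subset(\mathbb R/L\mathbb Z)\times(0,\infty)$ between the bottom $B=\{y=0\}$ and a free surface $S(t)$. The velocity $\bu$ and the pressure $p$ obey
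\begin{equation}\label{euler}
\p_t\bu+\bu\cdot\nabla\bu+\nabla p+g\be_2=0,\qquad \dv\bu=0\qquad\text{in }\Omega(t),
\end{equation}
with the boundary conditions
\begin{equation}\label{bc}
S(t)\text{ moves with the fluid},\qquad p=0\text{ on }S(t),\qquad \bu_2=0\text{ on }B.
\end{equation}
There is no surface tension, and the flow may be rotational. A traveling wave is a steady solution in the frame that moves with it. Such waves bifurcate from flat shear flows $(U(y),0)$, $0<y<h$, for a general class of vorticities \cite{CS}.

Hur and Lin \cite[Theorem 5.1]{HL} proved that small waves of wave number $\alpha$ and speed $c>\max U$ inherit linear instability from the shear flow. They assume that $U$ has a single inflection value $U_s$, that $-U''/(U-U_s)$ is bounded and positive, and that
\begin{equation}\label{HLhyp}
U(h)\ne U_s,\qquad g+U'(h)(U(h)-U_s)>0,\qquad \tfrac12\alpha_{\max}<\alpha<\alpha_{\max},
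\end{equation}
where $\alpha_{\max}$ is the largest neutral wave number belonging to $U_s$. Their analysis of the shear flows themselves was later amended \cite{HL13,RR}, and Liu and Zeng \cite{LiuZ} have described the spectrum of monotone flows in detail. For small waves with zero or constant vorticity, spectral instability is now known in many regimes \cite{BM,NS,HY,BMV,BCMV,HHY}.

Less is known about the nonlinear problem. In a fixed domain, linear instability leads to nonlinear instability \cite{Gr,Lin}, and Lin and Zeng \cite{LinZ} constructed unstable manifolds; see also \cite{LWZ}. With a free surface the equations are quasilinear. Rousset and Tzvetkov \cite{RT} proved the nonlinear transverse instability of solitary waves with surface tension. Chen and Su \cite{ChSu} proved the nonlinear modulational instability of small irrotational Stokes waves in deep water. Recently Shatah and Zeng \cite{SZ} constructed stable and unstable manifolds for irrotational waves with surface tension, and Shao and Yang \cite{SY} did so for capillary jets. We know of no corresponding result for pure gravity waves with general vorticity, even when the surface is flat.

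\medskip
\textbf{The main results.} Let $\mu\ge0$ be the Lyapunov exponent of the particle flow of a steady wave. It is zero if the wave has no stagnation point, and it is small if the wave is close to a shear flow. We always assume that there is no stagnation on the free surface.

Our first result (Theorem \ref{T:persist}) is that eigenvalues with $\re\lambda>3\mu$ persist under perturbation of the wave.

The second (Theorem \ref{T:ancient} and Corollary \ref{C:nonlinear}) is that every such eigenvalue gives exact solutions of \eqref{euler}--\eqref{bc} that leave the wave exponentially fast. The wave is then nonlinearly unstable modulo translations. It may have any amplitude and may overhang, and the Taylor sign condition is not required.

Together these give Theorem \ref{T:small}: \emph{all sufficiently small waves over an unstable shear flow are linearly and nonlinearly unstable.} The perturbations may have the period of the wave if $\alpha$, or a multiple of it, is an unstable wave number of the shear flow. Otherwise they have a multiple of that period. Compared with \cite[Theorem 5.1]{HL}, the structural assumption on $U$ and all of \eqref{HLhyp} are removed, critical layers are admitted, and the conclusion is nonlinear. The regularity assumed is the same. When $c>\max U$, the instability already shows in the shape of the free surface (Proposition \ref{P:profile}). Corollary \ref{C:nonlinear} also makes the known spectral instabilities of Stokes waves of finite depth nonlinear (Remark \ref{R:examples}).

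\medskip
\textbf{Ideas of the proofs.} As in \cite{HL}, we integrate along steady trajectories to turn the growing-mode problem into a holomorphic family of Fredholm operators. The hypotheses \eqref{HLhyp} serve there to make an auxiliary Neumann problem solvable. We treat the interior equation and the surface condition together, so no auxiliary problem arises.

The nonlinear solutions are series of exponentials with polynomial coefficients, as in Lyapunov's first method. The unknown is the displacement of particles from their steady trajectories, as in \cite{FR}. In the interior we use Cauchy's invariant. This follows Zheligovsky and Frisch \cite{ZF}, who used it to sum the Taylor series in time of Lagrangian trajectories. Exponential series near unstable shear flows in a fixed domain appear in \cite{Gr}, and they are summed in analytic spaces in \cite{GN}.

The new point concerns the free surface. Let $T$ be the derivative along the steady flow. All exponents $z$ in the series lie in a sector $|z|\le K\re z$, and there
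\[
T(z+T)^{-1}=I-z(z+T)^{-1}
\]
is uniformly bounded. Since the steady velocity does not vanish on the surface, $T$ controls the full tangential derivative. After one integration along trajectories, the dynamic boundary condition therefore loses no derivatives, and the series converges in a single H\"older space. No energy estimate or Cauchy theory is needed.

Section 2 concerns steady waves and their trajectories. Section 3 reduces the linearized problem to an operator equation. Section 4 proves the persistence of eigenvalues, and Section 5 treats the nonlinear problem.

\section{Steady waves and their particle trajectories}

Fix an integer $k\ge1$ and $\beta\in(0,1)$, and let $\|\cdot\|_{j,\beta}$ be the norm of $C^{j,\beta}(\bar\Omega)$. We write $a^\perp=(-a_2,a_1)$, $\curl a=\p_xa_2-\p_ya_1$ and $[f_1,f_2]=\p_xf_1\,\p_yf_2-\p_yf_1\,\p_xf_2$. Repeated indices are summed, and the dot product is extended bilinearly to complex vectors. We shall use
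\begin{equation}\label{lamb}
a\cdot\nabla a=\tfrac12\nabla|a|^2+(\curl a)\,a^\perp,\qquad \curl(fa^\perp)=\dv(fa).
\end{equation}

\begin{definition}
A \emph{steady wave of class $C^{k+2,\beta}$} is a pair $(\Omega,V)$ as follows. The region $\Omega$ lies between $B$ and a simple closed $C^{k+2,\beta}$ curve $S\subset\{y>0\}$ that winds once around the cylinder. The velocity is $V=(\p_y\psi_e,-\p_x\psi_e)$, where $\psi_e\in C^{k+2,\beta}(\bar\Omega)$ is constant on $B$ and on $S$. For some pressure $P$,
\[
V\cdot\nabla V+\nabla P+g\be_2=0\ \text{ in }\Omega,\qquad P=0\ \text{ and }\ V\ne0\ \text{ on }S.
\]
\end{definition}

A wave of period $L$ may also be regarded as a wave of period $NL$. Put
\[
T=V\cdot\nabla,\qquad D=\p_t+T,\qquad \omega_e=\curl V,\qquad A=TV+g\be_2=-\nabla P .
\]
Then $V^\perp=\nabla\psi_e$ and $T\psi_e=T\omega_e=0$. On $S$ the vorticity $\omega_e$ is constant and $A$ is normal, so
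\[
A=b\,\nabla\psi_e\quad\text{on }S,\qquad\text{with } b\in C^{k,\beta}(S).
\]

Let $X_s$ be the flow of $V$ on $\bar\Omega$. It preserves area, so $\sup|\nabla X_{-s}|=\sup|\nabla X_s|$. The Lyapunov exponent is
\[
\mu=\lim_{s\to\infty}s^{-1}\log\sup|\nabla X_s|.
\]
The push-forward of a vector field $u$ is $(X_s)_*u=(\nabla X_{-s})^{-1}\,u\circ X_{-s}$.

\begin{lemma}\label{L:flow}
{\rm (a)} If $V$ has no zero in $\bar\Omega$, or if $V$ is a shear flow, then $\mu=0$.

{\rm (b)} For $\mu'>\mu$ and $0\le j\le k$,
\[
\|f\circ X_s\|_{j,\beta}\le Ce^{(k+2)\mu'|s|}\|f\|_{j,\beta},\qquad
\|(X_s)_*u\|_{j,\beta}\le Ce^{(k+2)\mu'|s|}\|u\|_{j,\beta}.
\]
\end{lemma}

\begin{proof}
(a) For a shear flow $\nabla X_s$ is affine in $s$. If $V$ has no zero, let $N=\nabla\psi_e/|V|^2$. We have $\nabla X_s\,V=V\circ X_s$, and $\psi_e\circ X_s=\psi_e$ gives $\nabla X_s\,N=N\circ X_s+m_s\,V\circ X_s$ for a scalar $m_s$. Since $m_{s+s'}=m_s\circ X_{s'}+m_{s'}$, we get $|m_s|\le C(1+|s|)$.

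(b) It suffices to estimate the flow for $s\ge0$, the other sign being identical. For $2\le j\le k+1$, the tensor $W=\nabla^jX_s$ solves
\[
\p_sW=(\nabla V)(X_s)W+F_j,\qquad W|_{s=0}=0 .
\]
Here $F_j$ is a sum of terms $(\nabla^iV)(X_s)(\nabla^{j_1}X_s,\dots,\nabla^{j_i}X_s)$ with $i\ge2$ and $j_1+\dots+j_i=j$. The propagator from $s'$ to $s$ is $(\nabla X_{s-s'})\circ X_{s'}=O(e^{\mu'(s-s')})$. Duhamel's formula and induction give $|\nabla^jX_s|\le Ce^{j\mu's}$. A difference quotient of order $\beta$ of $W$ solves the same equation with a forcing of size $O(e^{(j+1)\mu's})$. Hence the $\beta$-seminorm of $\nabla^jX_s$ is $O(e^{(j+1)\mu's})$ for $1\le j\le k+1$.

The entries of $(\nabla X_{-s})^{-1}$ are, up to sign, entries of $\nabla X_{-s}$. By the chain rule, derivatives of order $j$ of $f\circ X_s$ and $(X_s)_*u$ are thus $O(e^{(j+1)\mu'|s|})$. Taking the $\beta$-seminorm costs at most one more factor $e^{\mu'|s|}$.
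\end{proof}

In the half-plane $H=\{\re z>(k+2)\mu\}$ define, by pointwise integration,
\[
R(z)f=\int_0^\infty e^{-zs}f\circ X_{-s}\,ds,\qquad G(z)u=\int_0^\infty e^{-zs}(X_s)_*u\,ds .
\]
By Lemma \ref{L:flow} these are holomorphic families of bounded operators on $C^{j,\beta}(\bar\Omega)$ for $j\le k$. For continuous $f$, the function $R(z)f$ is the unique continuous solution of $(z+T)\varphi=f$, as one sees by integrating along trajectories. Likewise, for $u\in C^{k,\beta}$ the field $\xi=G(z)u$ solves
\begin{equation}\label{G1}
(z+T)\xi-\xi\cdot\nabla V=u,
\end{equation}
and $\xi$ is tangent to $B$ if $u$ is. If $f\circ X_s=f$, then $((X_s)_*u)\cdot\nabla f=(u\cdot\nabla f)\circ X_{-s}$. Therefore
\begin{equation}\label{G2}
\xi\cdot\nabla\psi_e=R(z)(u\cdot\nabla\psi_e),\qquad \xi\cdot\nabla\omega_e=R(z)(u\cdot\nabla\omega_e).
\end{equation}

The operator $R(z)$ also acts on functions on $S$. Since $V\ne0$ there, we may parametrize $S$ by the travel time $\theta$, so that $T=d/d\theta$. Hence $R(z)$ is the inverse of $z+T:C^{j+1,\beta}(S)\to C^{j,\beta}(S)$ for $j\le k$, and its norm on $C^{j,\beta}(S)$ is at most $C/\re z$.

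By a \emph{sector} we mean a set $\Sigma=\{\re z\ge\sigma_0,\ |z|\le K\re z\}$ with $\sigma_0>(k+2)\mu$. In the operator norms of $C^{j,\beta}$, $j\le k$, we have
\begin{equation}\label{sector}
\|R(z)\|+\|G(z)\|\le \frac{C}{\re z},\qquad \|TR(z)\|+\|TG(z)\|\le C\qquad\text{for }z\in\Sigma .
\end{equation}
The first bound follows from Lemma \ref{L:flow}. The second follows from the first, from $TR=I-zR$, and from \eqref{G1}.

\section{Linearization of the water-wave problem}

\subsection{The growing-mode problem}
Linearizing \eqref{euler}--\eqref{bc} at $(\Omega,V)$ gives
\begin{equation}\label{lin}
\begin{gathered}
Du+u\cdot\nabla V+\nabla q=0,\quad \dv u=0\quad\text{in }\Omega,\qquad u_2=0\quad\text{on }B,\\
D\chi=u\cdot\nabla\psi_e,\quad q=b\chi\quad\text{on }S.
\end{gathered}
\end{equation}
Here $u$ and $q$ perturb the velocity and the pressure, and $\chi/\p_n\psi_e$ is the normal displacement of the surface. If $S$ is a graph and $\eta$ is its vertical displacement, then $\chi=\eta\,\p_y\psi_e$, and \eqref{lin} is the system of \cite[Section 3.1]{HL}.

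A \emph{growing mode} is a nonzero solution $e^{\lambda t}(u,\chi,q)$ of class $C^1$ with $\re\lambda>0$. We then call $\lambda$ an \emph{eigenvalue}. The velocity $u$ determines $\chi$ and $q$, so $u\ne0$.

\subsection{Reduction to an operator equation}
Let
\begin{gather*}
\cX=\{u\in C^{k,\beta}(\bar\Omega;\mathbb C^2):u_2=0\text{ on }B\},\\
\cY=C^{k-1,\beta}(\bar\Omega)\times C^{k-1,\beta}(\bar\Omega)\times C^{k,\beta}(S).
\end{gather*}
Define operators $\cX\to\cY$ by $\cE_\infty u=(\dv u,\ \curl u,\ u\cdot V|_S)$ and, for $z\in H$,
\begin{equation}\label{E}
\cE(z)u=\cE_\infty u+\big(0,\ R(z)(u\cdot\nabla\omega_e),\ -\omega_e\chi+TR(z)(b\chi)\big),
\end{equation}
where $\chi=R(z)(u\cdot\nabla\psi_e)|_S$.

\begin{lemma}\label{L:divcurl}
$\cE_\infty$ is an isomorphism. Moreover, $u=0$ is the only $C^1(\bar\Omega)$ solution of $\cE_\infty u=0$ with $u_2=0$ on $B$.
\end{lemma}

\begin{proof}
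Given $(f_1,f_2,f_3)\in\cY$, solve
\begin{align*}
\Delta\varphi&=f_1, & \varphi&=0\ \text{ on }S, & \p_y\varphi&=0\ \text{ on }B,\\
-\Delta\psi&=f_2, & \nabla\psi\cdot\nabla\psi_e&=f_3\ \text{ on }S, & \psi&=0\ \text{ on }B.
\end{align*}
On $S$ the vector $\nabla\psi_e$ is normal and nonzero. Each problem thus has a Dirichlet condition on one boundary component and a Neumann condition on the other. Schauder theory \cite[Chapter 6]{GT} gives $\varphi,\psi\in C^{k+1,\beta}(\bar\Omega)$. Then $u=\nabla\varphi+(\p_y\psi,-\p_x\psi)$ lies in $\cX$, and $\cE_\infty u=(f_1,f_2,f_3)$.

A $C^1$ solution of the homogeneous problem has a periodic stream function. This function is harmonic, vanishes on $B$, and has zero normal derivative on $S$. Hence it is zero.
\end{proof}

\begin{lemma}\label{L:fredholm}
{\rm (a)} In any sector, $\|\cE(z)-\cE_\infty\|\le C/\re z$.

{\rm (b)} $\cE(z)$ is Fredholm of index zero, and $\cE(z)^{-1}$ is meromorphic in $H$.

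{\rm (c)} The poles of $\cE^{-1}$ are the eigenvalues in $H$. At an eigenvalue $\lambda$, $\ker\cE(\lambda)$ consists of zero and the velocities of the growing modes. In particular, these modes satisfy $u\in C^{k,\beta}(\bar\Omega)$ and $\chi\in C^{k+1,\beta}(S)$.
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{sector}.

(b) The map $u\mapsto u\cdot\nabla\omega_e$ is compact from $\cX$ to $C^{k-1,\beta}(\bar\Omega)$. The map $u\mapsto\chi$ is bounded into $C^{k+1,\beta}(S)$, hence compact into $C^{k,\beta}(S)$. So $\cE(z)-\cE_\infty$ is compact and holomorphic. By (a), $\cE(z)$ is invertible for large real $z$. The analytic Fredholm theorem \cite{St} now shows that $\cE(z)^{-1}$ is meromorphic, with poles exactly where $\ker\cE(z)\neq0$.

(c) Let $u\in C^1(\bar\Omega)$ be divergence free, and put $F=(\lambda+T)u+u\cdot\nabla V$. Polarizing \eqref{lamb} gives
\begin{align*}
\curl F&=(\lambda+T)\curl u+u\cdot\nabla\omega_e\qquad\text{as distributions},\\
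F\cdot V&=(\lambda+T)(u\cdot V)-\omega_e\,u\cdot\nabla\psi_e .
\end{align*}
For a growing mode we have $\chi=R(\lambda)(u\cdot\nabla\psi_e)$ and $\curl F=0$, and $F\cdot V=-T(b\chi)$ on $S$. Applying $R(\lambda)$ to the last two identities shows that the expression \eqref{E} vanishes at $z=\lambda$.

It remains to see that $u\in\cX$. Suppose $u\in C^{j-1,\beta}$ with $1\le j\le k$, which is true for $j=1$. Then \eqref{E} gives $\curl u\in C^{j-1,\beta}$ and $u\cdot V\in C^{j,\beta}(S)$. Lemma \ref{L:divcurl}, with $j$ in place of $k$, gives $u\in C^{j,\beta}$. Thus $u\in\cX$ by induction.

Conversely, let $\cE(\lambda)u=0$. Then $\curl F=0$, and $F\cdot V=-T(b\chi)$ on $S$. The circulation of $F$ along $S$ is therefore zero, and $F=-\nabla q$ for a periodic $q$. Since $T(q-b\chi)=0$ on $S$, we may add a constant to $q$ so that $q=b\chi$ there.
\end{proof}

\section{Linear instability of waves near an unstable shear flow}

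In this section $k=1$. We say that steady waves $(\Omega_j,V_j)$ of class $C^{3,\beta}$ and period $L$ \emph{converge} to the steady wave $(\Omega,V)$ if there are diffeomorphisms $\Theta_j:\bar\Omega\to\bar\Omega_j$ preserving $B$ such that
\[
\Theta_j\to\id\quad\text{and}\quad V_j\circ\Theta_j\to V\qquad\text{in }C^{2,\beta}(\bar\Omega).
\]

\begin{theorem}[Persistence of eigenvalues]\label{T:persist}
Let $(\Omega_j,V_j)$ converge to $(\Omega,V)$. Then $\limsup\mu_j\le\mu$. A number $\lambda$ with $\re\lambda>3\mu$ is an eigenvalue of $(\Omega,V)$ if and only if it is a limit of eigenvalues $\lambda_j$ of $(\Omega_j,V_j)$.
\end{theorem}

\begin{proof}
The fields $W_j=(\nabla\Theta_j)^{-1}V_j\circ\Theta_j$ tend to $V$ in $C^{1,\beta}$. Their flows $X_s^j$ therefore tend to $X_s$ in $C^1$, uniformly for bounded $s$. Given $\mu'>\mu$, choose $s_0>0$ with $\sup|\nabla X_{\pm s_0}|<e^{\mu's_0}$. The same inequality holds for $X^j$ when $j$ is large. Iterating it gives
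\begin{equation}\label{unif}
\sup|\nabla X^j_s|\le Ce^{\mu'|s|},
\end{equation}
with $C$ independent of $j$. This proves the first assertion.

Fix $\beta'\in(0,\beta)$, and define $\cX$ and $\cY$ with $\beta'$ in place of $\beta$. By Lemma \ref{L:fredholm}(c) this does not change the eigenvalues. Pull the operator \eqref{E} of the $j$th wave back to $\Omega$ by composing each component with $\Theta_j$, and call the result $\cE_j(z)$. We claim that
\begin{equation}\label{conv}
\|\cE_j(z)-\cE(z)\|_{\cX\to\cY}\to0\quad\text{locally uniformly in }\re z>3\mu.
\end{equation}

The coefficients $(\nabla\Theta_j)^{-1}$, $V_j\circ\Theta_j$, $\omega_j\circ\Theta_j$ and $b_j\circ\Theta_j$ converge in $C^{1,\beta}$, and $(\nabla\omega_j)\circ\Theta_j$ converges in $C^{0,\beta}$. On $S$, the operators $z+W_j\cdot\nabla:C^{2,\beta'}\to C^{1,\beta'}$ converge in norm, and so do their inverses. This deals with all terms except the interior resolvents $R_j(z)$ of $W_j$.

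By \eqref{unif}, the $R_j(z)$ are uniformly bounded on $C^{0,\beta}(\bar\Omega)$. Also
\[
\sup|(R_j(z)-R(z))f|\le C\|f\|_{0,\beta}\int_0^\infty e^{-s\re z}\sup\operatorname{dist}(X^j_{-s},X_{-s})^\beta\,ds,
\]
and the integral tends to zero by dominated convergence. By interpolation, $R_j(z)\to R(z)$ in norm from $C^{0,\beta}$ to $C^{0,\beta'}$. Since $u\mapsto u\cdot\nabla\omega_e$ is bounded from $\cX$ to $C^{0,\beta}$, \eqref{conv} follows.

If $\cE(\lambda)$ is invertible, then so is $\cE_j(z)$ for $z$ near $\lambda$ and $j$ large. Now let $\lambda$ be an eigenvalue, and take a small circle around it on which $\cE$ is invertible. By \eqref{conv}, the $\cE_j^{-1}$ are uniformly bounded on the circle for large $j$. Suppose that for infinitely many $j$ there is no eigenvalue inside. For these $j$ the maximum principle bounds $\cE_j(\lambda)^{-1}$ uniformly. Then $\cE(\lambda)$ is injective, a contradiction.
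\end{proof}

Consider now a shear flow $U\in C^{2,\beta}([0,h])$ in a frame of speed $c\ne U(h)$. It is the steady wave $V=(U-c,0)$, with $\mu=0$, $\omega_e=-U'$ and $b=g/(U(h)-c)$. The operator $\cE(\lambda)$ commutes with horizontal translations. Its kernel contains no nonzero field independent of $x$: such a field is $(u_1(y),0)$ with $u_1'=0$ and $u_1(h)=0$. For $m\ne0$, put
\[
u=(\phi',-im\phi)e^{imx},\qquad \lambda=-im(c_*-c).
\]
Then $R(\lambda)$ acts as division by $im(U-c_*)$, and $\cE(\lambda)u=0$ becomes the Rayleigh system \cite{Yih,HL}
\begin{equation}\label{ray}
\begin{gathered}
(U-c_*)(\phi''-m^2\phi)=U''\phi,\qquad \phi(0)=0,\\
(U(h)-c_*)^2\phi'(h)=\big(g+U'(h)(U(h)-c_*)\big)\phi(h).
\end{gathered}
\end{equation}
We call $m>0$ an \emph{unstable wave number} if \eqref{ray} has a nonzero solution with $\im c_*>0$. We call $U$ \emph{unstable} if it has an unstable wave number.

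The unstable wave numbers form an open set. Indeed, solve the differential equation with $\phi(0)=0$ and $\phi'(0)=1$. The difference of the two sides of the surface condition is then continuous in $m$ and holomorphic in $\im c_*>0$. It is nonzero for large $|c_*|$, so its zeros are isolated, and Rouch\'e's theorem applies.

\section{Nonlinear instability of periodic water waves}

\subsection{The main theorems and examples}
By a classical solution of \eqref{euler}--\eqref{bc} we mean one for which $\bu$ is $C^1$ in $(t,x,y)$ and $p$ is $C^1$ in $(x,y)$, up to the boundary.

\begin{theorem}[Exact solutions issuing from growing modes]\label{T:ancient}
Let $(\Omega,V)$ be a steady wave of class $C^{k+2,\beta}$. Let $Z_1$ be a finite set of eigenvalues, closed under conjugation, with
\[
\sigma:=\min_{\lambda\in Z_1}\re\lambda>(k+2)\mu .
\]
Let $E$ be the space of real-valued functions $\ell(t)=\sum_{\lambda\in Z_1}e^{\lambda t}u_\lambda$ with $u_\lambda\in\ker\cE(\lambda)$, normed by $|\ell|=\sum\|u_\lambda\|_{k,\beta}$. There are $r,C>0$ with the following properties.

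{\rm (a)} For each $\ell\in E$ with $|\ell|<r$ there is a classical solution of \eqref{euler}--\eqref{bc} on $(-\infty,0]$ of the form
\[
\Omega(t)=\Phi(t)(\Omega),\qquad \Phi(t)=\id+\xi(t),\qquad \bu(t)\circ\Phi(t)=V+w(t),
\]
where $\Phi(t)$ is an area-preserving diffeomorphism. With $u=w-\xi\cdot\nabla V$, it satisfies
\begin{gather}
\|\xi(t)\|_{k,\beta}+\|\xi(t)\|_{C^{k+1,\beta}(S)}+\|w(t)\|_{k,\beta}\le C|\ell|e^{\sigma t},\label{est1}\\
\|u(t)-\ell(t)\|_{k,\beta}+\Big\|\xi(t)-\sum_\lambda e^{\lambda t}G(\lambda)u_\lambda\Big\|_{k,\beta}\le C|\ell|^2e^{3\sigma t/2}.\label{est2}
\end{gather}

{\rm (b)} The map $\ell\mapsto(\xi(0),w(0))$ is a real-analytic embedding of $\{|\ell|<r\}$ into $C^{k,\beta}\times C^{k,\beta}$.

{\rm (c)} Suppose that no sum of two or more elements of $Z_1$, with repetitions allowed, is an eigenvalue. Then the image in {\rm (b)} is invariant backward in time: for $s\le0$, the solution with parameter $\ell(\cdot+s)$ is the time translate by $s$ of the solution with parameter $\ell$.
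\end{theorem}

We measure the departure from the wave in a weak norm and modulo translations. Let $\mathbf 1_\Omega$ be the indicator function of $\Omega$, and put
\[
d(t)=\min_a\big\|(\mathbf 1_{\Omega(t)},\mathbf 1_{\Omega(t)}\bu(t))-(\mathbf 1_\Omega,\mathbf 1_\Omega V)(\cdot-a\be_1)\big\|_{L^1}.
\]
Thus $d(t)=0$ exactly when the state at time $t$ is a translate of the wave.

\begin{definition}\label{D:unstable}
The wave is \emph{nonlinearly unstable in $C^{k,\beta}$ at rate $\sigma$} if there are $\theta,C>0$ with the following property. For each $\delta\in(0,1)$ there are a classical solution on an interval $[0,t_\delta]$ and a diffeomorphism $\Phi:\bar\Omega\to\overline{\Omega(0)}$ such that
\begin{gather*}
\|\Phi-\id\|_{k,\beta}+\|\Phi-\id\|_{C^{k+1,\beta}(S)}+\|\bu(0)\circ\Phi-V\|_{k,\beta}\le\delta,\\
d(t_\delta)\ge\theta,\qquad t_\delta\le\sigma^{-1}|\log\delta|+C .
\end{gather*}
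\end{definition}

\begin{corollary}[Linear instability implies nonlinear instability]\label{C:nonlinear}
If a steady wave of class $C^{k+2,\beta}$ has an eigenvalue with $\re\lambda>(k+2)\mu$, then it is nonlinearly unstable in $C^{k,\beta}$ at rate $\re\lambda$. In particular, this holds for every linearly unstable wave without stagnation points.
\end{corollary}

\begin{theorem}[Instability of small-amplitude waves]\label{T:small}
Let $U\in C^{2,\beta}([0,h])$ be unstable, and let $c\ne U(h)$ and $\alpha>0$. Let $(\Omega_\epsilon,V_\epsilon)$ be steady waves of class $C^{3,\beta}$ and period $2\pi/\alpha$ that converge to $(U-c,0)$ as $\epsilon\to0$. There are positive integers $n,N$ such that $m=n\alpha/N$ is an unstable wave number. Fix any such pair, and let $c_*$ be an unstable speed for $m$. For all small $\epsilon$ the following hold, for perturbations of period $2\pi N/\alpha$.

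{\rm (a)} The wave has a growing mode with $(u,\chi)\in C^{1,\beta}\times C^{2,\beta}$, whose eigenvalue $\lambda_\epsilon$ tends to $-im(c_*-c)$ as $\epsilon\to0$.

{\rm (b)} The wave is nonlinearly unstable in $C^{1,\beta}$ at rate $\re\lambda_\epsilon$. If the waves are of class $C^{k+2,\beta}$, the same holds in $C^{k,\beta}$.
\end{theorem}

\begin{proposition}[Instability of the profile]\label{P:profile}
In Theorem \ref{T:small} suppose that $c>\max U$, and write the steady and perturbed surfaces as graphs of $\eta_\epsilon$ and $\eta(t)$. Then {\rm (b)} remains true with $d(t)$ replaced by $\min_a\|\eta(t)-\eta_\epsilon(\cdot-a)\|_{L^1}$.
\end{proposition}

\begin{remark}[Examples]\label{R:examples}
(1) The small waves of \cite{CS} are given by height functions on a fixed strip, which converge in $C^{3,\beta}$ as the amplitude tends to zero. Hence they converge in the sense of Section 4. These are the waves considered in \cite[Theorem 5.1]{HL}, where $\alpha$ itself is an unstable wave number. That is the case $n=N=1$ of Theorem \ref{T:small}.

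(2) Let $U\in C^6([0,h])$ with $U'>0$. By \cite[Theorem 1.1]{LiuZ}, for every $\alpha>0$ the system \eqref{ray} with $m=\alpha$ has a neutral speed $c>\max U$. Small waves bifurcate at this speed \cite[Section 2]{HL}. By the same theorem of \cite{LiuZ}, $U$ is unstable if $U''$ has a nondegenerate interior zero, or if the set $\{U''>0\}$ accumulates at $0$ or at $h$. Over any such flow, the small waves of \emph{every} wavelength are therefore nonlinearly unstable.

If $U''>0$ on $(0,h)$, then all large wave numbers are unstable \cite[Theorem 1.2]{LiuZ}, so we may take $N=1$ for every $\alpha$. An example is $U=e^y$, which has no inflection point.

(3) Stokes waves of finite depth have $\mu=0$. The papers \cite{BMV,BCMV} give unstable eigenvalues of small Stokes waves for open intervals of Floquet exponents, the former whenever $\alpha h>1.363\ldots$ A rational exponent yields a growing mode whose period is a multiple of the wavelength. By Corollary \ref{C:nonlinear}, these waves are nonlinearly unstable in every $C^{k,\beta}$.

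(4) The hypothesis of Theorem \ref{T:ancient}(c) can always be arranged. Take a sector containing a given eigenvalue in $H$. It is closed under addition, and by Lemma \ref{L:fredholm} it contains only finitely many eigenvalues. Let $\lambda$ be one of largest real part, and take $Z_1=\{\lambda,\bar\lambda\}$.
\end{remark}

\begin{remark}
Unlike \cite{LinZ,SZ} in their settings, we do not show that every solution converging exponentially to the wave belongs to the family constructed. Eigenvalues with $\re\lambda\le3\mu$ are not treated. The number $\theta$ may depend on the wave and on $k$.
\end{remark}

\subsection{Reduction to equations for the displacement}
We seek solutions whose particle paths are $t\mapsto\Phi(t)(X_t(\cdot))$, with $\Phi=\id+\xi$. The velocity at the point $\Phi$ is then $v=D\Phi=V+w$. Here and below,
\[
w=D\xi,\qquad u=w-\xi\cdot\nabla V,\qquad \chi=\xi\cdot\nabla\psi_e .
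\]

\begin{lemma}\label{L:lagr}
Let $\xi,w\in C^1((-\infty,0];C^1(\bar\Omega))$ be real, with $w=D\xi$ and with $\xi_2=0$ on $B$. Suppose that $\|\xi(t)\|_{C^1}$ is uniformly small and tends to zero as $t\to-\infty$, and that
\begin{align}
\dv u&=-[w_1,\xi_2]-[\xi_1,w_2] &&\text{in }\Omega,\label{N1}\\
\curl u+\xi\cdot\nabla\omega_e&=-[w_i,\xi_i]+\omega_e[\xi_1,\xi_2] &&\text{in }\Omega,\label{N2}\\
D(u\cdot V-\omega_e\chi+w\cdot T\xi)&=-T\big(b\chi-\tfrac12w\cdot w\big) &&\text{on }S.\label{N3}
\end{align}
Then $\Phi(t)$ preserves area, and $\Omega(t)=\Phi(t)(\Omega)$, $\bu=v\circ\Phi^{-1}$ is a classical solution of \eqref{euler}--\eqref{bc}.
\end{lemma}

\begin{proof}
Since $\xi$ is small in $C^1$ and $\xi_2=0$ on $B$, the map $\Phi(t)$ is a diffeomorphism onto the region between $B$ and $S(t)=\Phi(t)(S)$. The curves $t\mapsto\Phi(t)(X_t(\cdot))$ are the trajectories of $\bu$. Hence the kinematic conditions hold on $S(t)$ and on $B$.

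Let $J=\det\nabla\Phi=1+\dv\xi+[\xi_1,\xi_2]$. Using $\dv V=0$, we compute
\begin{align*}
[V_1,\xi_2]+[\xi_1,V_2]&=-\dv(\xi\cdot\nabla V),\\
[V_i,\xi_i]+\curl(\xi\cdot\nabla V)&=\xi\cdot\nabla\omega_e+\omega_e\dv\xi .
\end{align*}
Consequently
\begin{align*}
J\,(\dv\bu)\circ\Phi&=[v_1,\Phi_2]+[\Phi_1,v_2]=\dv u+[w_1,\xi_2]+[\xi_1,w_2],\\
J\,(\curl\bu)\circ\Phi&=[v_i,\Phi_i]=\omega_e+\curl u+\xi\cdot\nabla\omega_e+\omega_e\dv\xi+[w_i,\xi_i].
\end{align*}
By \eqref{N1}, $\dv\bu=0$. Liouville's formula shows that $J(t)\circ X_t$ is independent of $t$, and letting $t\to-\infty$ gives $J=1$. Thus $\dv\xi=-[\xi_1,\xi_2]$, and \eqref{N2} gives $(\curl\bu)\circ\Phi=\omega_e$. Since $D\omega_e=0$, the vorticity of $\bu$ is transported by $\bu$. By \eqref{lamb}, the continuous field
\[
F=\p_t\bu+\bu\cdot\nabla\bu+g\be_2=(A+Dw)\circ\Phi^{-1}
\]
is therefore curl free.

It remains to find the tangential part of $F$ on $S(t)$. By \eqref{lamb}, $TV=\frac12\nabla|V|^2+\omega_e\nabla\psi_e$, so that $u\cdot V-\omega_e\chi=w\cdot V-TV\cdot\xi$. On $S$ we have $b\chi=A\cdot\xi$ and $A\cdot V=0$. Also $T\xi=w-\p_t\xi$ is $C^1$ in space, $DT\xi=Tw$, and $T(TV)=TA$. Hence \eqref{N3} reads
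\begin{align*}
0&=D(w\cdot V-TV\cdot\xi+w\cdot T\xi)+T\big(A\cdot\xi-\tfrac12w\cdot w\big)\\
&=Dw\cdot V+Dw\cdot T\xi+A\cdot T\xi=(A+Dw)\cdot T\Phi .
\end{align*}
Since $V\ne0$ on $S$, the vector $T\Phi$ is a nonzero tangent to $S(t)$. So $F$ is normal to $S(t)$, and in particular it has zero circulation. Thus $F=-\nabla p$ for a periodic $p$ that vanishes on $S(t)$.
\end{proof}

\subsection{Proof of Theorem \ref{T:ancient}}
We first fix the constants. Let $Z_n$ be the finite set of sums of $n$ elements of $Z_1$, and let $\Lambda=\max_{Z_1}|\lambda|$. Choose $\nu\in(0,\sigma/4]$ with $\sigma-\nu>(k+2)\mu$. Let $\Delta_n$ be the union of the closed discs of radius $n\nu$ centered at the points of $Z_n$. On $\Delta_n$,
\[
\re z\ge n(\sigma-\nu),\qquad |z|\le n(\Lambda+\nu).
\]
All the sets $\Delta_n$ thus lie in one sector. By Lemmas \ref{L:divcurl} and \ref{L:fredholm}(a), there is $n_0\ge2$ such that $\|\cE(z)^{-1}\|\le C$ on $\Delta_n$ for all $n\ge n_0$. Let $\kappa\ge1$ be an integer bounding the orders of the poles of $\cE^{-1}$ in the finite set $\bigcup_{n<n_0}Z_n$. Put $\rho=2\kappa/\nu$. All constants below are independent of $n$.

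For a Banach space $\mathcal B$, let $\cP_n(\mathcal B)$ be the space of functions
\[
f(t)=\sum_{z\in Z_n}\ \sum_{0\le j\le\kappa(n-1)}t^je^{zt}f_{z,j},\quad f_{z,j}\in\mathcal B,\qquad\text{with norm}\quad |f|=\sum\rho^j\|f_{z,j}\|.
\]
Let $\cP_n'(\mathcal B)$ be the subspace on which only $j\le\kappa(n-2)$ occur. A bounded bilinear map of the coefficient spaces induces a bilinear map $\cP_{n'}\times\cP_{n''}\to\cP'_{n'+n''}$ with the same bound. Since $(|t|/\rho)^j\le e^{j|t|/\rho}\le e^{n\nu|t|}$, we have
\begin{equation}\label{eval}
\|f(t)\|\le e^{n(\sigma-\nu)t}|f|\qquad\text{for }t\le0 .
\end{equation}

Let $\mathcal M(z)$ be an operator-valued function, holomorphic near $z\in Z_n$. For a polynomial $\pi$ put
\[
\mathcal M(\p_t)\big(e^{zt}\pi(t)\big)=e^{zt}\sum_{i\ge0}\frac1{i!}\,\p_z^i\mathcal M(z)\,\p_t^i\pi(t).
\]
This does not raise the degree of $\pi$. It gives $\p_t$ for $\mathcal M(z)=z$, and by Leibniz's rule it turns products of symbols into compositions.

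\begin{lemma}\label{L:symbol}
{\rm (a)} If $\mathcal M$ is holomorphic near $\Delta_n$ and $\|\mathcal M\|\le M_*$ on $\Delta_n$, then $|\mathcal M(\p_t)f|\le2M_*|f|$ for $f\in\cP_n$.

{\rm (b)} For $n\ge2$ there is a linear map $\cI:\cP_n'(\cY)\to\cP_n(\cX)$ with $\cE(\p_t)\cI f=f$ and $|\cI f|\le C|f|$. It commutes with complex conjugation. If $Z_n$ contains no eigenvalue, then $\cI=\cE^{-1}(\p_t)$.
\end{lemma}

\begin{proof}
(a) Cauchy's estimate gives $\|\p_z^i\mathcal M(z)\|/i!\le M_*(n\nu)^{-i}$. Each differentiation of $\pi$ multiplies the weighted norm of its coefficients by at most $\kappa n/\rho=n\nu/2$. Sum the geometric series.

(b) On terms whose exponent $z$ is not a pole, let $\cI=\cE^{-1}(\p_t)$. For $n\ge n_0$ this covers all terms, and the bound follows from (a). At a pole $z$, write $\cE(z')^{-1}=(z'-z)^{-\kappa}\mathcal N(z')$ with $\mathcal N$ holomorphic near $z$. Let $\tilde\pi$ be obtained from $\pi$ by integrating $\kappa$ times from $t=0$, and put $\cI(e^{zt}\pi)=\mathcal N(\p_t)(e^{zt}\tilde\pi)$. The degree rises by at most $\kappa$, and
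\[
\cE(\p_t)\cI(e^{zt}\pi)=(\p_t-z)^\kappa(e^{zt}\tilde\pi)=e^{zt}\pi .
\]
For $n<n_0$ only finitely many exponents and degrees occur, so $\cI$ is bounded. It commutes with conjugation because $\cE(\bar z)\bar u=\overline{\cE(z)u}$.
\end{proof}

To each $u\in\cP_n(\cX)$ we associate $\xi=G(\p_t)u$ and $w=u+\xi\cdot\nabla V$. By \eqref{G1}, $w=D\xi$, and $\xi_2=0$ on $B$. By \eqref{sector} and Lemma \ref{L:symbol}(a),
\begin{equation}\label{key}
|\xi|+|w|+|T\xi|\le C|u|\qquad\text{in }\cP_n(C^{k,\beta}(\bar\Omega)).
\end{equation}
For $u\in\cP_{n'}(\cX)$ and $\tilde u\in\cP_{n''}(\cX)$, define $\cQ=(\cQ_1,\cQ_2,\cQ_3)$ by
\begin{align*}
\cQ_1(u,\tilde u)&=-[w_1,\tilde\xi_2]-[\xi_1,\tilde w_2],\\
\cQ_2(u,\tilde u)&=-[w_i,\tilde\xi_i]+\omega_e[\xi_1,\tilde\xi_2],\\
\cQ_3(u,\tilde u)&=\big(-w\cdot T\tilde\xi+\tfrac12TR(\p_t)(w\cdot\tilde w)\big)\big|_S .
\end{align*}
The spaces $C^{k-1,\beta}(\bar\Omega)$ and $C^{k,\beta}(S)$ are algebras. Hence \eqref{key}, \eqref{sector} and Lemma \ref{L:symbol}(a) give
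\begin{equation}\label{bilinear}
|\cQ(u,\tilde u)|\le C|u|\,|\tilde u|\qquad\text{in }\cP'_{n'+n''}(\cY).
\end{equation}

\begin{proof}[Proof of Theorem \ref{T:ancient}]
(a) Define $u^{(n)}\in\cP_n(\cX)$ by
\begin{equation}\label{rec}
u^{(1)}=\ell,\qquad u^{(n)}=\cI\sum_{n'+n''=n}\cQ(u^{(n')},u^{(n'')})\quad(n\ge2).
\end{equation}
These functions are real. By \eqref{bilinear} and Lemma \ref{L:symbol}(b), there is a constant $M$ with $|u^{(n)}|\le M\sum|u^{(n')}||u^{(n'')}|$. The Catalan numbers satisfy this recursion with equality when $M=1$, and the $j$th of them is at most $4^j$. Hence
\begin{equation}\label{catalan}
|u^{(n)}|\le(4M)^{n-1}|\ell|^n .
\end{equation}

Let $|\ell|<r\le1/(8M)$. Let $u,\xi,w$ be the sums of $u^{(n)},\xi^{(n)},w^{(n)}$. By \eqref{eval}, \eqref{key} and \eqref{catalan}, these series and the series for $T\xi$ converge in $C^{k,\beta}(\bar\Omega)$, uniformly for $t\le0$. They may be differentiated termwise in $t$, because $\p_t$ has norm $O(n)$ on $\cP_n$. In particular $w=D\xi$.

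The first terms are $O(|\ell|e^{\sigma t})$. The terms with $n\ge2$ sum to $O(|\ell|^2e^{2(\sigma-\nu)t})$, and $2(\sigma-\nu)\ge3\sigma/2$. This proves \eqref{est2}. It also proves \eqref{est1}, since the bound on $T\xi$ controls $\xi|_S$ in $C^{k+1,\beta}(S)$.

By construction,
\[
\cE(\p_t)u^{(1)}=0,\qquad \cE(\p_t)u^{(n)}=\sum_{n'+n''=n}\cQ(u^{(n')},u^{(n'')}).
\]
By \eqref{G2}, $R(\p_t)(u^{(n)}\cdot\nabla\omega_e)=\xi^{(n)}\cdot\nabla\omega_e$, and similarly with $\psi_e$ in place of $\omega_e$. Summing the first two components over $n$ therefore gives \eqref{N1} and \eqref{N2}; the double series converge absolutely. To the third component apply $D$, and note that $D\,TR(\p_t)=T$. Summing gives \eqref{N3}. After decreasing $r$, Lemma \ref{L:lagr} applies and completes (a).

(b) The term $u^{(n)}$ is a homogeneous polynomial of degree $n$ in $\ell$, and \eqref{catalan} holds on the complexification of $E$. Hence the map is analytic. Its derivative at zero is $\ell\mapsto(\xi^{(1)}(0),w^{(1)}(0))$. Since $E$ has finite dimension, it suffices to show that this derivative is injective, and then to decrease $r$.

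Suppose that it vanishes at $\ell$. Then the solution $(\ell,\chi,q)$ of \eqref{lin} has $\ell=0$ and $\chi=0$ at $t=0$. At that time $\nabla q=-\p_t\ell$. So $q$ is harmonic, $\p_yq=0$ on $B$, and $q=0$ on $S$. Hence $q=0$, and $\p_t\ell$ and $\p_t\chi$ vanish at $t=0$. The time derivative is again a solution of \eqref{lin}, so by induction all time derivatives of $\ell$ vanish at $t=0$. Thus $\ell=0$.

(c) Under the hypothesis, $\cI=\cE^{-1}(\p_t)$ for all $n\ge2$. Then every operation in \eqref{rec} commutes with time translation.
\end{proof}

\subsection{Proofs of the instability statements}

\begin{proof}[Proof of Corollary \ref{C:nonlinear}]
Apply Theorem \ref{T:ancient} with $Z_1=\{\lambda,\bar\lambda\}$ and a fixed small $\ell\ne0$. We claim that $d(t_0)>0$ for some $t_0\le0$.

Otherwise, at each time the state is a translate of the wave. Let $\tilde P$ be the corresponding translate of $P$. Then \eqref{euler} gives $\nabla(p-\tilde P)=-\p_t\bu$. So $p-\tilde P$ is harmonic, has zero normal derivative on $B$, and vanishes on $S(t)$. Hence $\p_t\bu=0$.

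By \eqref{est1}, on each compact subset of $\Omega$ we then have $\bu(t)=V$ for all sufficiently negative $t$. On such a set
\[
u=V\circ\Phi-V-\xi\cdot\nabla V=O(e^{2\sigma t}),
\]
and \eqref{est2} gives $e^{-\sigma t}\ell(t)\to0$ as $t\to-\infty$. But $e^{-\sigma t}\ell(t)$ is periodic or constant in $t$. Thus $\ell=0$, which proves the claim.

Put $\theta=d(t_0)$, and start the solution at time $t_0-\sigma^{-1}|\log\delta|-C$ with $C$ large. By \eqref{est1}, its data at that time are $\delta$-close to the wave in the sense of Definition \ref{D:unstable}. The last assertion of the corollary follows from Lemma \ref{L:flow}(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:small}]
The integers $n,N$ exist because the set of unstable wave numbers is open and nonempty. Take $L=2\pi N/\alpha$. By \eqref{ray}, $\lambda_0=-im(c_*-c)$ is an eigenvalue of the shear flow, for which $\mu=0$. Theorem \ref{T:persist} gives $\mu_\epsilon\to0$ and eigenvalues $\lambda_\epsilon\to\lambda_0$. Thus $\re\lambda_\epsilon>(k+2)\mu_\epsilon$ for small $\epsilon$. Lemma \ref{L:fredholm}(c) now gives (a), and Corollary \ref{C:nonlinear} gives (b).
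\end{proof}

\begin{proof}[Proof of Proposition \ref{P:profile}]
Let $(u,\chi)$ be a growing mode of the shear flow with eigenvalue $\lambda_0$. Each nonzero Fourier component of it has a wave number $m'\neq0$, and solves \eqref{ray} with the nonreal speed $c+i\lambda_0/m'$. For such a component $\phi(h)\ne0$, since otherwise $\phi'(h)=0$ as well. Hence $\chi\ne0$.

By the semicircle theorem for \eqref{ray} \cite{Yih}, the real part of a nonreal speed is at most $\max U$, which is less than $c$. So $\im\lambda_0/m'>0$. It follows that $\im\lambda_0\ne0$ and that all the $m'$ have the same sign. Therefore $\chi$ is not a complex multiple of a real function.

Now let $(u_\epsilon,\chi_\epsilon)$ be growing modes with eigenvalues $\lambda_\epsilon$, pulled back and normalized as elements of the space $\cX$ used in \eqref{conv}. Then $\cE(\lambda_0)u_\epsilon\to0$. Since $\cE(\lambda_0)$ is Fredholm, every sequence $\epsilon\to0$ has a subsequence along which $(u_\epsilon,\chi_\epsilon)$ converges uniformly to a mode $(u,\chi)$ as above. The complex multiples of real functions form a closed set. So for small $\epsilon$ the eigenvalue $\lambda=\lambda_\epsilon$ is not real, and the vertical displacement $\eta_*=\chi_\epsilon/\p_y\psi_\epsilon$ is not a complex multiple of a real function.

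Fix such an $\epsilon$, and scale the mode so that Theorem \ref{T:ancient} applies to its real part. From $\eta(t,x+\xi_1)=\eta_\epsilon(x)+\xi_2$ on the surface, together with \eqref{G2} and \eqref{est2}, we obtain
\[
\eta(t)=\eta_\epsilon+\re(e^{\lambda t}\eta_*)+O(e^{3\sigma t/2}),\qquad\sigma=\re\lambda .
\]
As $t\to-\infty$, the limit points of $e^{-\sigma t}(\eta(t)-\eta_\epsilon)$ are thus the functions $\re(e^{i\vartheta}\eta_*)$, $\vartheta\in\mathbb R$.

Suppose that $\eta(t)=\eta_\epsilon(\cdot-a(t))$ for all $t\le0$. Then $\eta_\epsilon$ is not constant, since $\eta_*\neq0$, and $a(t)\to0$ modulo its least period. So $\eta(t)-\eta_\epsilon=-a(t)(\eta_\epsilon'+o(1))$, and all the limit points are real multiples of $\eta_\epsilon'$. Then $\eta_*$ is a complex multiple of $\eta_\epsilon'$, a contradiction. Hence some $\eta(t_0)$ is not a translate of $\eta_\epsilon$, and we conclude as in the proof of Corollary \ref{C:nonlinear}.
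\end{proof}

\end{document}
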